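\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathscr D}
\newcommand{\Q}{\mathscr Q}
\newcommand{\W}{\mathscr W}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\tg}{\widetilde\gamma}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Markov convexity and Lipschitz quotients of subsets of $\ell_q$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
It is proved that a geodesic metric space is Markov $p$-convex for some $p$ precisely when it is a Lipschitz quotient of a subset of a uniformly convex Banach space. That Banach space can be taken to be $\ell_q(\Gamma)$ for any $q>p+1$, and the threshold $p+1$ is sharp. For normed spaces the threshold drops to $p$, and for $1<r<2$ the space $L_r$ is a Lipschitz quotient of a subset of Hilbert space. In every metric space, Markov $p$-convexity is shown to imply Markov $q$-convexity for all $q>p$.
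\end{abstract}

\tableofcontents

\section{Introduction}

A Lipschitz surjection $f:S\to X$ between metric spaces is a \emph{Lipschitz quotient mapping} if there is $c>0$ such that
\begin{equation}\label{eq:LQ}
\forall z\in S\quad \forall x\in X\quad \exists z'\in f^{-1}(x),\qquad d(z,z')\le c\,d(f(z),x).
\end{equation}
This nonlinear form of the conclusion of the open mapping theorem appears in Gromov's book~\cite{Gro}. Its systematic study was begun by Bates, Johnson, Lindenstrauss, Preiss and Schechtman~\cite{BJLPS}. We call $X$ a \emph{subquotient} of a Banach space $Z$ if there is a Lipschitz quotient mapping from a subset of $Z$ onto $X$. This property passes to subsets of $X$, by restricting the mapping to their preimages. Johnson, Lindenstrauss, Preiss and Schechtman~\cite{JLPS} showed that every separable complete geodesic space is a Lipschitz quotient of $\ell_1$. The purpose of this paper is to identify the subquotients of uniformly convex spaces.

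For $p\ge 2$, a Banach space is \emph{$p$-convex} if it has an equivalent norm such that for some $K>0$ and all vectors $a,b$,
\begin{equation}\label{eq:pconvex}
\|a\|^p+K^{-p}\|b\|^p\le \frac{\|a+b\|^p+\|a-b\|^p}{2}.
\end{equation}
By Pisier's theorem~\cite{Pis}, the superreflexive spaces, i.e., those with an equivalent uniformly convex norm, are exactly the spaces that are $p$-convex for some $p$. For $1<r<\infty$, the space $L_r$ is $p$-convex if and only if $p\ge\max\{r,2\}$; see~\cite{BCL}. Building on Bourgain's metric description of superreflexivity~\cite{Bou}, Lee, Naor and Peres introduced the following invariant.

\begin{definition}[\cite{LNP}]
Given a Markov chain $\{M_t\}_{t\in\Z}$ and $u\in\Z$, let $\{\widetilde M_t(u)\}_{t\in \Z}$ be a copy of the chain which coincides with it until time $u$ and is conditionally independent of it afterwards. A metric space $X$ is \emph{Markov $p$-convex} if there is $\Pi<\infty$ such that all Markov chains and all $X$-valued functions $f$ on their state spaces satisfy
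\begin{equation}\label{eq:MC}
\sum_{k=0}^\infty\sum_{t\in\Z}2^{-kp}\,\E\, d\big(f(M_t),f(\widetilde M_t(t-2^k))\big)^p\le \Pi^p\sum_{t\in\Z}\E\, d\big(f(M_t),f(M_{t-1})\big)^p.
\end{equation}
\end{definition}

A chain that makes a single random jump shows that~\eqref{eq:MC} fails for $p\le1$ as soon as $X$ has two points, so we always assume that $p>1$. Our starting point is the following theorem.

\begin{theorem}[Mendel and Naor~\cite{MN}]\label{thm:MN}
For Banach spaces, $p$-convexity and Markov $p$-convexity are equivalent. Markov $p$-convexity passes to Lipschitz quotients. In particular, all the subquotients of a $p$-convex Banach space are Markov $p$-convex.
\end{theorem}

Thus in a Banach space~\eqref{eq:MC} always comes from a uniformly convex norm. There is a similar explanation for metric trees, whose Markov $2$-convexity comes from an embedding into Hilbert space~\cite{LNP}. For other spaces bi-Lipschitz embeddings cannot play this role. Li proved that the Heisenberg group is Markov $4$-convex~\cite{Li16}, while it admits no bi-Lipschitz embedding into a superreflexive space~\cite{CK,LN}; see Ostrovskii's survey~\cite{Ost} for a discussion.

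Our main result is that, nevertheless, the Markov convexity of a geodesic space is always inherited from a uniformly convex norm, through the last assertion of Theorem~\ref{thm:MN}. Recall that $X$ is \emph{quasiconvex} if any $x,y\in X$ are joined by a curve of length at most a constant multiple of $d(x,y)$.

\begin{theorem}\label{thm:main}
Let $X$ be a quasiconvex metric space which is Markov $p$-convex, and let $q>p+1$. Then $X$ is a subquotient of $\ell_q(\Gamma)$ for some set $\Gamma$. If $X$ is separable then it is a subquotient of $\ell_q$.
\end{theorem}

\begin{corollary}\label{cor:char}
The following properties of a metric space $X$ are equivalent.
\begin{enumerate}
\item $X$ is isometric to a subset of a geodesic space which is Markov $p$-convex for some $p$.
\item $X$ is a subquotient of $\ell_q(\Gamma)$ for some $q\in(1,\infty)$ and some set $\Gamma$.
\item $X$ is a subquotient of a superreflexive Banach space.
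\end{enumerate}
When $X$ is quasiconvex, they hold if and only if $X$ is Markov $p$-convex for some $p$.
\end{corollary}

For example, every Carnot group is Markov $p$-convex for some $p$ by~\cite{Li14}, and is therefore a subquotient of some $\ell_q$.

Theorem~\ref{thm:main} is also a transference principle. Suppose that an inequality
\[
\sum_{u,v\in T}a_{uv}|h(u)-h(v)|^q\le \sum_{uv\in E(T)}w_{uv}|h(u)-h(v)|^q,\qquad a_{uv},w_{uv}\ge0,
\]
holds for all real-valued functions $h$ on a finite tree $T$. Then it holds for $X$-valued functions, up to a factor that depends only on $X$ and $q$. To see this, lift the function edge by edge using~\eqref{eq:LQ}, and apply the inequality to each coordinate. So the single inequality~\eqref{eq:MC} implies all the inequalities of this kind with $q>p+1$.

The loss of $1$ in the exponent is necessary.

\begin{theorem}\label{thm:sharp}
For every $p\ge2$ and $q\in[2,p+1)$ there is a separable geodesic space which is Markov $p$-convex, yet is not a subquotient of any $q$-convex Banach space.
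\end{theorem}

Theorem~\ref{thm:sharp} rules out the use of Banach spaces in order to deduce Markov $q$-convexity from Markov $p$-convexity when $q$ is slightly larger than $p$. Whether this implication holds for general metric spaces is recorded as open in~\cite{Ost}. A separate stopping time argument settles the question.

\begin{theorem}\label{thm:monotone}
Every Markov $p$-convex metric space is Markov $q$-convex for all $q>p$.
\end{theorem}

\subsection{Banach spaces as subquotients}

By~\cite{BJLPS}, a Banach space which is a Lipschitz quotient of all of $L_q$, $1<q<\infty$, is isomorphic to a linear quotient of $L_q$. Once subsets are allowed, essentially the only restriction that survives is the one given by Theorem~\ref{thm:MN}.

\begin{theorem}\label{thm:banach}
A separable $p$-convex Banach space is a subquotient of $\ell_q$ for every $q>p$. Consequently, a separable Banach space is superreflexive if and only if it is a subquotient of $\ell_q$ for some $q\in(1,\infty)$.
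\end{theorem}

For the classical spaces we reach the endpoint as well.

\begin{theorem}\label{thm:Lr}
For every $r\in(1,2)$, the space $L_r$ is a Lipschitz quotient of a subset of $\ell_2$.
\end{theorem}

Mendel and Naor deduced from Theorem~\ref{thm:MN} that $L_r$ is not a subquotient of $L_q$ when $2\le q<r$. Since $L_q$ contains both $\ell_2$ and $\ell_q$, Theorems~\ref{thm:MN}, \ref{thm:banach} and~\ref{thm:Lr} complete the picture.

\begin{corollary}
For $r,q\in(1,\infty)$, the space $L_r$ is a subquotient of $L_q$ if and only if $r\le\max\{q,2\}$.
\end{corollary}

\subsection{Overview of the proofs}

As in~\cite{JLPS}, we build quotient mappings on a tree of paths. The task is to follow a point which moves in $X$ at unit speed by a point which moves in $\ell_q$ at bounded speed, without knowing the future. Two histories that end far apart in $X$ must end far apart in $\ell_q$.

We do this by forecasting the motion at every time scale. Each time a forecast is revised, the size of the revision is written into a coordinate that belongs to the current history alone. The use of disjoint coordinates on different branches goes back to the tree embeddings of~\cite{Bou,Mat,LNP}. If the forecast errors satisfy a Carleson condition, the speed of writing can be kept bounded by an exponential damping factor, a device borrowed from Jones' work on the $\bar\partial$ equation~\cite{Jon83}. This is carried out in Section~\ref{sec:forecast}.

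Inequality~\eqref{eq:MC} says that a random path with a known law can be forecast well on average. In Section~\ref{sec:markov} we use the minimax theorem to obtain one forecast that works for every path, as is customary in the theory of prediction~\cite{CL}. We then introduce a restarting rule which makes the forecast work in every time window; compare the goal of~\cite{DGS}. The exponent $p+1$ appears when an average error is converted into a maximal error.

In a Banach space one can forecast by linear extrapolation, and this loss does not occur. Theorem~\ref{thm:Lr} needs a further construction, in which the displacement is stored linearly in a family of weighted $L_2$ spaces and is gradually moved between them.

The notation $A\lesssim B$ means that $A\le CB$, where $C$ may depend only on the exponents and on the constants that appear in the hypotheses.

\section{Forecasts yield Lipschitz quotients}\label{sec:forecast}

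Let $X$ be quasiconvex. Fix a dense subset $X_0\subseteq X$, countable if $X$ is separable, and a point $o\in X_0$. For each ordered pair of distinct points $x,y\in X_0$ fix a curve from $x$ to $y$ of length $\lesssim d(x,y)$. In a Banach space we take $o=0$ and use straight segments.

A \emph{path} is a mapping $\gamma:\R\to X$ which equals $o$ on $(-\infty,0]$, then traverses finitely many of these curves at unit speed, and is constant from the time $T_\gamma$ at which it finishes. We write $\gamma|_t$ for the restriction of $\gamma$ to $(-\infty,t]$.

\begin{lemma}\label{lem:lift}
Let $Z$ be a Banach space and $C\ge1$. Suppose that each path $\gamma$ is assigned a $C$-Lipschitz curve $H_\gamma:[0,\infty)\to Z$, so that $H_\gamma(t)$ depends only on $\gamma|_t$, and so that for all paths $\gamma,\tg$ and all $t\ge0$,
\begin{equation}\label{eq:separate}
d(\gamma(t),\tg(t))\le C\|H_\gamma(t)-H_{\tg}(t)\|.
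\end{equation}
Then $X$ is a subquotient of $\R\oplus_1 Z$.
\end{lemma}

\begin{proof}
Let $S_0$ be the set of points $z_\gamma=(T_\gamma,H_\gamma(T_\gamma))$. If $T=T_\gamma\le T_{\tg}=\widetilde T$ then
\[
d(\gamma(T),\tg(\widetilde T))\le \widetilde T-T+C\|H_\gamma(T)-H_{\tg}(T)\|\le (1+C^2)\|z_\gamma-z_{\tg}\|.
\]
So $f(z_\gamma)=\gamma(T_\gamma)$ is a well defined Lipschitz mapping from $S_0$ onto $X_0$. Appending one more curve to $\gamma$ shows that $f$ satisfies~\eqref{eq:LQ} for some $c$.

Extend $f$ continuously to a mapping from $\overline{S_0}$ into the completion of $X$. Let $z\in\overline{S_0}$, $x\in X$ and $\eta>0$. Start from a point of $S_0$ that is close to $z$, and lift step by step a sequence in $X_0$ which converges rapidly to $x$. The lifts converge to a point $z'$ with $f(z')=x$ and $\|z-z'\|\le c\,d(f(z),x)+\eta$. Hence the restriction of $f$ to $f^{-1}(X)$ satisfies~\eqref{eq:LQ} with constant $c+1$.
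\end{proof}

We shall use the two grids
\[
\D_i=\big\{2^k\big([0,1)+j+(-1)^ki/3\big):\ j,k\in\Z\big\},\qquad i\in\{0,1\}.
\]
In either grid, an interval $I=[a_I,b_I)$ has two children and a parent $\widehat I$. We write $I^+=I+|I|$. At scale $2^k$ the endpoints of the two grids are at distance at least $2^k/3$ from each other. This gives the familiar \emph{one-third trick}: every nondegenerate compact interval $T$ is contained in some $J\in\D_0\cup\D_1$ with $|J|\le6|T|$.

Fix one of the grids. A \emph{Carleson weight} is a family of numbers $\omega_I=\omega_I(\gamma)\in[0,1]$ such that $\omega_I(\gamma)$ depends only on $I$ and $\gamma|_{a_I}$, and such that for some $K$,
\begin{equation}\label{eq:carleson}
\sum_{I\subseteq J}\omega_I(\gamma)|I|\le K|J|\qquad\text{for all $J$ and $\gamma$.}
\end{equation}
Given such a weight and $q\ge1$, define
\begin{equation}\label{eq:defH}
c_I(t)=\one_I(t)\exp\Big(-\sum_{I':\ t\in I'\subseteq I}\omega_{I'}\Big),\qquad
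H_\gamma(t)=\sum_I\omega_I^{1/q}\Big(\int_0^tc_I\Big)\,\mathbf e_{(I,\gamma|_{a_I})}\in\ell_q(\Gamma).
\end{equation}
Here $\Gamma$ is the set of all pairs $(I,\gamma|_{a_I})$, which is countable if $X$ is separable, and the $\mathbf e$'s are the coordinate vectors.

\begin{lemma}\label{lem:damping}
The curve $H_\gamma$ is $1$-Lipschitz, and $c_I(t)$ and $H_\gamma(t)$ depend on $\gamma$ only through $\gamma|_t$. We have $\int_Ic_I\ge e^{-K}|I|$. If $\gamma|_{a_I}\ne\tg|_{a_I}$ and $b_I\le t$, then
\begin{equation}\label{eq:paid}
|I|\,\omega_I(\gamma)^{1/q}\le e^K\|H_\gamma(t)-H_{\tg}(t)\|_q.
\end{equation}
\end{lemma}

\begin{proof}
Only intervals $I'$ with $a_{I'}\le t$ enter the definition of $c_I(t)$, which gives the assertion about dependence. For fixed $t$, the sum $\sum_I\omega_Ic_I(t)$ is either zero or a lower Riemann sum for part of $\int_0^\infty e^{-x}dx$. Thus $\sum_I\omega_Ic_I(t)^q\le1$, and Minkowski's inequality gives the Lipschitz bound.

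The lower bound on $\int_Ic_I$ follows from~\eqref{eq:carleson} and Jensen's inequality. Under the last assumption we have $I\subseteq[0,t]$, and the coordinate $(I,\gamma|_{a_I})$ of $H_{\tg}(t)$ vanishes. This proves~\eqref{eq:paid}.
\end{proof}

\begin{definition}\label{def:forecast}
For $m\in\N$ let $\D^m=\{I\in\D_0:\ 2^{-m}\le|I|\le2^m\}$, and let $\Q$ be a finite set of paths. A \emph{forecast} assigns to each $\gamma\in\Q$ and $I\in\D^m$ a function $P_I^\gamma:I\to X$ which depends only on $I$ and $\gamma|_{a_I-|I|}$. Its errors are
\[
\e_I(\gamma)=\frac1{|I|}\sup_{t\in I}d\big(\gamma(t),P_I^\gamma(t)\big).
\]
We say that $X$ is \emph{$s$-forecastable} if there is $K$ such that for all $\Q$ and $m$, some forecast satisfies
\begin{equation}\label{eq:forecast}
\sum_{I\in\D^m,\ I\subseteq J}\e_I(\gamma)^s|I|\le K|J|\qquad\text{for all }J\in\D^m\text{ and }\gamma\in\Q.
\end{equation}
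\end{definition}

\begin{proposition}\label{prop:forecast}
If $X$ is $s$-forecastable and $q>s\ge1$, then $X$ is a subquotient of $\ell_q(\Gamma)$ for some set $\Gamma$, which is countable if $X$ is separable.
\end{proposition}

\begin{proof}
Fix $\Q,m$ and a forecast satisfying~\eqref{eq:forecast}, so that $\e_I\le K^{1/s}$. For $2^{-m}\le|I|<2^m$ define the size of the revision that is made at time $a_I$ by
\[
\alpha_I(\gamma)=\frac1{|I|}\sup_{t\in I^+}d\Big(P^\gamma_{I^+}(t),P^\gamma_{\widehat{I^+}}(t)\Big)\le\e_{I^+}(\gamma)+2\e_{\widehat{I^+}}(\gamma).
\]
Set $\alpha_I=0$ for the other $I\in\D_0$. Then $\alpha_I(\gamma)$ depends only on $\gamma|_{a_I}$, it is at most $A=3K^{1/s}$, and $\sum_{I\subseteq J}\alpha_I^s|I|\lesssim|J|$ for all $J\in\D_0$.

Given $t\ge0$, let $I_k\in\D_0$ be the interval of length $2^k$ with $t\in I_k^+$. Suppose that $t\le2^m$ and $\gamma,\tg\in\Q$. The two paths agree until time $a_{I_m}\le0$. Let $k_0\ge-m$ be the least integer for which they agree until time $a_{I_{k_0}}$. They then have the same forecast on $I_{k_0}^+$. Pass from $\gamma(t)$ to this common forecast through the forecasts on $I_k^+$, $-m\le k\le k_0$, and do the same for $\tg(t)$. The triangle inequality gives
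\begin{equation}\label{eq:chain}
d(\gamma(t),\tg(t))\le A2^{-m}+\sum_{k:\ \gamma|_{a_{I_k}}\ne\tg|_{a_{I_k}}}2^k\big(\alpha_{I_k}(\gamma)+\alpha_{I_k}(\tg)\big).
\end{equation}

Let $\Q$ exhaust the set of paths, let $m\to\infty$, and take the limits of the numbers $\alpha_I(\gamma)$ along an ultrafilter. The limits are defined for all paths and retain the three properties listed above. They satisfy~\eqref{eq:chain} without the term $A2^{-m}$, because the series involves only $k$ with $2^k\le t$ and so converges uniformly.

Apply Lemma~\ref{lem:damping} to the Carleson weight $\omega_I=(\alpha_I/A)^s$, and put $\rho=\|H_\gamma(t)-H_{\tg}(t)\|_q$. By~\eqref{eq:paid}, each $\alpha_{I_k}$ that occurs in~\eqref{eq:chain} is $\lesssim\min\{1,(\rho/2^k)^{q/s}\}$. Since $q>s$,
\[
d(\gamma(t),\tg(t))\lesssim\sum_{k\in\Z}2^k\min\big\{1,(\rho/2^k)^{q/s}\big\}\lesssim\rho.
\]
Lemma~\ref{lem:lift} concludes the proof.
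\end{proof}

\section{Markov convex spaces admit forecasts}\label{sec:markov}

By Proposition~\ref{prop:forecast}, Theorem~\ref{thm:main} is a consequence of the following statement.

\begin{proposition}\label{prop:markov}
A quasiconvex Markov $p$-convex space is $(p+1)$-forecastable.
\end{proposition}

Throughout this section $s=p+1$, the parameters $\Q$ and $m$ are fixed, and all intervals belong to $\D^m$. We first treat one time window at a time.

\begin{lemma}\label{lem:window}
There is $K=K(p,\Pi)$ such that for each $J$ there is a forecast $P^J$, defined on the intervals $I\subseteq J$, whose errors satisfy $\e_I^J(\gamma)\le4$ and
\begin{equation}\label{eq:window}
\sum_{I\subseteq J}\e_I^J(\gamma)^s|I|\le K|J|\qquad\text{for all }\gamma\in\Q.
\end{equation}
\end{lemma}

\begin{proof}
Consider the pseudometric $\Delta_I(\gamma,\tg)=|I|^{-1}\sup_{t\in I}d(\gamma(t),\tg(t))$. It is at most $4$ if the two paths agree until time $a_I-|I|$.

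Let $\gamma$ be a random element of $\Q$ with an arbitrary law. Let $\gamma^u$ denote a copy of $\gamma$ which is conditionally independent of it given $\gamma|_u$. Then
\begin{equation}\label{eq:earlier}
v\le u\implies\E\,d(\gamma(t),\gamma^u(t))^p\le2^p\,\E\,d(\gamma(t),\gamma^v(t))^p.
\end{equation}
Indeed, take $\gamma^v$ to be conditionally independent of $(\gamma,\gamma^u)$ given $\gamma|_v$. The pairs $(\gamma,\gamma^v)$ and $(\gamma^u,\gamma^v)$ have the same law, so~\eqref{eq:earlier} follows from the triangle inequality.

Let $\eta\le2^{-m}$ be a power of $2$. The histories $\gamma|_t$, observed at the times $t\in\eta\Z\cap[a_J-2|J|,b_J]$, form a Markov chain, which we keep constant before and after these times. Apply~\eqref{eq:MC} to the function that sends $\gamma|_t$ to $\gamma(t)$. There are $3|J|/\eta$ steps, each of length at most $\eta$, so
\[
\sum_{k:\ \eta\le2^k\le2|J|}2^{-kp}\,\eta\sum_{t\in J\cap\eta\Z}\E\,d\big(\gamma(t),\gamma^{t-2^k}(t)\big)^p\le3\Pi^p|J|.
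\]
If $t\in I$ and $2^k=2|I|$ then $t-2^k\le a_I-|I|$. Using~\eqref{eq:earlier} and then letting $\eta\to0$, we get
\[
\sum_{I\subseteq J}|I|^{-p}\,\E\int_Id\big(\gamma(t),\gamma^{a_I-|I|}(t)\big)^p\,dt\le3\cdot4^p\Pi^p|J|.
\]
A nonnegative $2$-Lipschitz function on $I$ with supremum $\Delta|I|$, where $\Delta\le4$, is at least $\Delta|I|/2$ on a set of measure at least $\Delta|I|/8$. Therefore, with $K_0=24\cdot8^p\Pi^p$,
\begin{equation}\label{eq:average}
\E\sum_{I\subseteq J}\Delta_I\big(\gamma,\gamma^{a_I-|I|}\big)^s|I|\le K_0|J|.
\end{equation}

For each $I\subseteq J$, partition $\Q$ into classes according to the history until time $a_I-|I|$. A \emph{strategy} $\nu$ is a choice of a probability measure on each class, for each $I$. Let $\nu_{I,\gamma}$ be the measure chosen on the class of $\gamma$, and set
\[
\Phi(\nu,\gamma)=\sum_{I\subseteq J}|I|\int\Delta_I(\gamma,\tg)^s\,d\nu_{I,\gamma}(\tg).
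\]
The strategies form a finite dimensional compact convex set, and $\Phi$ is affine in $\nu$. By~\eqref{eq:average}, for every law on $\Q$ its conditional laws form a strategy with $\E\,\Phi(\nu,\gamma)\le K_0|J|$. The minimax theorem yields a single strategy with $\Phi(\nu,\gamma)\le K_0|J|$ for all $\gamma\in\Q$.

In each class choose a path $\zeta$ which minimizes $\int\Delta_I(\zeta,\cdot)^sd\nu_{I,\zeta}$. Use its restriction to $I$ as the forecast for the whole class. For $\gamma$ in this class, the triangle inequality in $L_s(\nu_{I,\gamma})$ gives $\Delta_I(\gamma,\zeta)^s\le2^s\int\Delta_I(\gamma,\cdot)^sd\nu_{I,\gamma}$. Thus~\eqref{eq:window} holds with $K=2^sK_0$.
\end{proof}

The errors of $P^J$ could be concentrated in a small part of $J$. To correct this, we replace a forecast on the second half of an interval whenever it has done badly on the first half.

\begin{proof}[Proof of Proposition~\ref{prop:markov}]
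Fix $\gamma\in\Q$. Say that $J\subsetneq R$ is \emph{costly for $R$} if
\[
\sum_{I\subseteq J}\e_I^R(\gamma)^s|I|>4K|J|.
\]
We designate certain intervals as \emph{restarts}, in order of decreasing length. All intervals of length $2^m$ are restarts. A shorter interval is a restart if it is a right child, and its left sibling is costly for the smallest restart that contains their parent. By induction, whether $R$ is a restart depends only on $\gamma|_{a_R}$.

Call the maximal restarts that are strictly contained in a restart $R$ its \emph{successors}. They are covered by the parents of the maximal intervals that are costly for $R$. By~\eqref{eq:window}, their total length is at most $|R|/2$. Summing over generations, we see that for every $J$,
\begin{equation}\label{eq:packing}
\sum_{R\subseteq J,\ R\text{ a restart}}|R|\le2|J|.
\end{equation}

For a restart $R$ and $J\subseteq R$, let $C_R(J)$ be the sum of $\e_I^R(\gamma)^s|I|$ over those $I\subseteq J$ that lie in no successor of $R$. We claim that
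\begin{equation}\label{eq:regime}
C_R(J)\le A|J|,\qquad\text{where }A=4K+2\cdot4^s.
\end{equation}
This is clear if $|J|=2^{-m}$ or if $J$ lies in a successor of $R$. Otherwise we use induction on $|J|$. If the left child of $J$ is not costly for $R$, then $C_R(J)\le4^s|J|+2K|J|+A|J|/2=A|J|$. If it is costly, then the right child is a successor, and $C_R(J)\le4^s|J|+A|J|/2$. This proves~\eqref{eq:regime}.

On an interval $I$ we now use the forecast $P^R$, where $R\supseteq I$ is the smallest restart such that either $a_R<a_I$ or $|R|=2^m$. If $R\supseteq I$ and $a_R<a_I$ then $a_R\le a_I-|I|$. So this is a forecast in the sense of Definition~\ref{def:forecast}.

Fix $J$. The intervals $I\subseteq J$ that use the smallest restart containing them contribute at most $3A|J|$ to the sum in~\eqref{eq:forecast}, by~\eqref{eq:packing} and~\eqref{eq:regime}. Every other $I\subseteq J$ shares its left endpoint either with $J$, or with a restart $R$ satisfying $I\subseteq R\subseteq J$. By~\eqref{eq:packing}, these intervals have total length at most $6|J|$, so they contribute at most $6\cdot4^s|J|$.
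\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:char}]
In view of Theorems~\ref{thm:MN} and~\ref{thm:main}, only the implication $3\Rightarrow1$ needs an argument. Join each pair of distinct points $x,y\in X$ by a new segment of length $d(x,y)$. With the shortest path metric, this gives a geodesic space $X^\#$ which contains $X$ isometrically. It suffices to show that $X^\#$ is a subquotient of a superreflexive space.

Let $Z$ be superreflexive, $S\subseteq Z$, and let $f:S\to X$ be $1$-Lipschitz and satisfy~\eqref{eq:LQ}. For $z\in S$ and $x\ne f(z)$ choose $z'$ as in~\eqref{eq:LQ}, put $\ell=d(f(z),x)$, and adjoin to $S$ the arc
\[
[0,\ell]\ni u\mapsto\Big(z+\frac u\ell(z'-z),\ \min\{u,\ell-u\}\,\mathbf e_{(z,x)}\Big)\in Z\oplus_2\ell_2(S\times X).
\]
Extend $f$ by mapping this arc, according to the parameter $u$, onto the segment from $f(z)$ to $x$. The extension is $1$-Lipschitz on each arc, because $\|z-z'\|\ge\ell$.

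If two points at distance $\rho$ are not on a common arc, their second coordinates are orthogonal. So each of them is within parameter distance $\rho$ of a point of $S$, and their images are at distance at most $(2c+3)\rho$. Finally, the arcs are $(c+1)$-Lipschitz, so lifting geodesics segment by segment gives~\eqref{eq:LQ} with constant $c+1$.
\end{proof}

\section{Uniformly convex Banach spaces are subquotients of $\ell_q$}\label{sec:banach}

\subsection{Forecasting by linear extrapolation}

For a curve $\gamma$ in a Banach space and a bounded interval $T$, let
\[
\beta(\gamma,T)=\frac1{|T|}\inf_{A\text{ affine}}\ \sup_{t\in T}\|\gamma(t)-A(t)\|.
\]
Let $I^*$ be the closed interval which is concentric with $I$ and has length $25|I|$. Estimates of the following kind are well known; see~\cite{Dor,Jon90} and, for vector-valued functions, \cite{HN}. We include the short proof.

\begin{lemma}\label{lem:beta}
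Let $\gamma:\R\to Z$ be a locally Lipschitz curve in a $p$-convex Banach space. For either grid and every measurable $U\subseteq\R$,
\[
\sum_{I:\ I^*\subseteq U}\beta(\gamma,I^*)^p|I|\lesssim\int_U\|\dot\gamma\|^p.
\]
In particular, if $\gamma$ is $1$-Lipschitz then $\sum_{I\subseteq J}\beta(\gamma,I^*)^p|I|\lesssim|J|$.
\end{lemma}

\begin{proof}
Since $Z$ is reflexive, $\gamma$ is the integral of its derivative. Replacing $\dot\gamma$ by $\dot\gamma\one_U$, we may assume that $U=\R$. Let $2\delta_I$ be the distance between the averages of $\dot\gamma$ on the two children of $I$. Applying~\eqref{eq:pconvex} to these averages and telescoping gives $\sum_I\delta_I^p|I|\lesssim\int\|\dot\gamma\|^p$. By comparing successive piecewise affine interpolants of $\gamma$ on $J$,
\[
\beta(\gamma,J)|J|^{1/p}\le|J|^{1/p}\sum_{j=0}^\infty2^{-j}\max_{\substack{I\subseteq J\\|I|=2^{-j}|J|}}\delta_I\le\sum_{j=0}^\infty2^{-j(1-1/p)}\Big(\sum_{\substack{I\subseteq J\\|I|=2^{-j}|J|}}\delta_I^p|I|\Big)^{1/p}.
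\]
Minkowski's inequality now gives $\sum_J\beta(\gamma,J)^p|J|\lesssim\int\|\dot\gamma\|^p$ for each of the two grids. The one-third trick, applied to the intervals $I^*$, finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:banach}]
Let $P_I^\gamma$ be the affine function which agrees with $\gamma$ at the times $a_I-2|I|$ and $a_I-|I|$. Then $\e_I(\gamma)\lesssim\beta(\gamma,I^*)$. By Lemma~\ref{lem:beta}, a $p$-convex space is therefore $p$-forecastable, and Proposition~\ref{prop:forecast} applies. The second assertion follows from the first and from Theorem~\ref{thm:MN}.
\end{proof}

\subsection{$L_r$ is a subquotient of Hilbert space}

Here we prove Theorem~\ref{thm:Lr}. Fix $r\in(1,2)$, and let $\Omega$ be the disjoint union of two copies of $[0,1]$. Given a path $\gamma$ in $L_r$, let $g(t)\in L_r(\Omega)$ consist of the positive and negative parts of $\dot\gamma(t)$, and let $G(t)=\int_0^tg$. Thus $g$ is a nonnegative step function which vanishes for $t<0$, and $\|g(t)\|_r\le1$. Moreover, $\gamma(t)$ is the difference of the two components of $G(t)$. We write $g_I$ for the average of $g$ on $I$.

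\subsubsection{Storing a vector in Hilbert space}

Fix a smooth function $\chi$, compactly supported in $(1/2,2)$, with $\sum_{j\in\Z}\chi(2^{-j}a)=1$ for all $a>0$. Define $\Psi:[0,\infty)\to\ell_2(\Z)$ and a linear mapping $L$ on finitely supported sequences by
\[
\Psi(a)=\big(2^{j(r/2-1)}a\chi(2^{-j}a)\big)_{j\in\Z},\qquad Lh=\sum_j2^{j(1-r/2)}h_j.
\]
Then $L\Psi(a)=a$, $|\Psi(a)|\lesssim a^{r/2}$ and $|\Psi''(a)|\lesssim a^{r/2-2}$. We apply both mappings pointwise on $\Omega$, so $\Psi(g_I)$ has norm $\lesssim1$ in the Hilbert space $\mathcal H=L_2(\Omega;\ell_2)$. Suppose that $h\in\mathcal H$ is pointwise finitely supported, and that $h_j$ vanishes wherever $2^j>2\phi$, for some function $\phi\ge0$. Then $|Lh|\lesssim\phi^{1-r/2}|h|$, and by H\"older's inequality,
\begin{equation}\label{eq:decode}
\|Lh\|_r\lesssim\|\phi\|_r^{1-r/2}\|h\|_{\mathcal H}.
\end{equation}

Fix one of the grids. If $I',I''$ are the children of $I$, put
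\[
v_I=\Psi(g_I)-\frac{\Psi(g_{I'})+\Psi(g_{I''})}2,\qquad u_I=g_I^{r/2}-\frac{g_{I'}^{r/2}+g_{I''}^{r/2}}2\ge0.
\]
By the bound on $\Psi''$, there is $C$ such that $\langle\Psi(a),e\rangle-Ca^{r/2}$ is convex for every unit vector $e$. Hence $|v_I|\lesssim u_I$ pointwise. The vector $|I|v_I$ merges the two halves of $I$ into a single stored item. We shall add it during the interval $I+2|I|$. Accordingly, write $U_I=u_{I-2|I|}$. Note that $U_I$ depends only on $\gamma|_{a_I}$, and that $\|U_I\|_2\le1$.

\begin{lemma}\label{lem:transfer}
There is $A=A(r)\ge1$ such that $\int_J\big\|\sum_{I\subseteq J}\one_I(t)U_I\big\|_2^2\,dt\le A^2|J|/2$ for every $J$.
\end{lemma}

\begin{proof}
Fix a point of $\Omega$. By telescoping, the sum of $u_{I_1}|I_1|$ over $I_1\subseteq I$ is at most $g_I^{r/2}|I|$. Also,
\[
u_Ig_I^{r/2}\lesssim\frac{g_{I'}^r+g_{I''}^r}2-g_I^r,
\]
since both sides are comparable to $\delta^2g_I^r$ when $g_{I'}=(1+\delta)g_I$ and $g_{I''}=(1-\delta)g_I$. Expanding the square and telescoping once more,
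\[
\int_J\Big(\sum_{I\subseteq J}u_I\one_I\Big)^2\le2\sum_{I\subseteq J}u_Ig_I^{r/2}|I|\lesssim\int_Jg^r.
\]
If $\psi\ge0$ and $\psi^*$ is its uncentered Hardy--Littlewood maximal function, then $\int_I\psi\le3\int_{I-2|I|}\psi^*$. So, by duality and the maximal theorem,
\[
\int_J\Big(\sum_{I\subseteq J}U_I\one_I\Big)^2\lesssim\int_\R\Big(\sum_{I\subseteq J}u_{I-2|I|}\one_{I-2|I|}\Big)^2\lesssim\int_{J^*}g^r.
\]
It remains to integrate over $\Omega$.
\end{proof}

Since $g$ vanishes at negative times, $U_I=0$ for all sufficiently long intervals that contain a given point. We may therefore \emph{mark} intervals from the top down, as follows. Mark $I$ if $\|\sum U_{I_1}\|_2>A$, where the sum is over those $I_1\supseteq I$ that are strictly contained in every marked strict ancestor of $I$. Whether $I$ is marked depends only on $\gamma|_{a_I}$.

By Lemma~\ref{lem:transfer} and the positivity of the $U_I$, the maximal marked intervals strictly inside a marked interval cover at most half of it. Thus the marked intervals in any $J$ have total length at most $2|J|$. Since $L_r$ is $2$-convex, Lemma~\ref{lem:beta} shows that
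\[
\omega_I=\frac12\Big(\one_{\{I\text{ is marked}\}}+\beta\big(G,[a_I-12|I|,a_I]\big)^2\Big)
\]
is a Carleson weight, with some constant $K=K(r)$. Let $c_I$ and $H=H_\gamma$ be given by~\eqref{eq:defH} with $q=2$.

Along a run of consecutive nested unmarked intervals, the sum of the $U_I$ has norm at most $A$. Each marked interval contributes a factor of at most $e^{-1/2}$ to the damping. Summing a geometric series, we find that for every $t$ and $J$,
\begin{equation}\label{eq:damped}
\Big\|\sum_Ic_I(t)U_I\Big\|_2\lesssim1\qquad\text{and}\qquad\Big\|\sum_{I\supsetneq J}\kappa_IU_I\Big\|_2\lesssim1,\quad\text{where }\kappa_I=\exp\Big(-\sum_{J\subsetneq I_1\subseteq I}\omega_{I_1}\Big).
\end{equation}
For $t\ge0$ define
\[
\sigma_I(t)=\min\Big\{1,\frac{e^K}{|I|}\int_{-\infty}^tc_{I+2|I|}\Big\},
\]
\[
F(t)=\int_0^t\Psi(g)+\sum_I\sigma_I(t)|I|v_I,\qquad N(t)=\int_0^t\exp\Big(-\sum_I\omega_I\one_I\Big).
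\]
By Lemma~\ref{lem:damping},
\begin{equation}\label{eq:schedule}
\sigma_I(t)=0\ \text{ for }t\le b_I+|I|,\qquad\sigma_I(t)=1\ \text{ for }t\ge b_I+2|I|.
\end{equation}
All terms of the series in $F$ vanish at $t=0$. The first bound in~\eqref{eq:damped} shows that the series converges unconditionally in $\mathcal H$, and that $F$ has Lipschitz constant $\lesssim1$. The triple $(H(t),N(t),F(t))$ lies in a separable Hilbert space and depends only on $\gamma|_t$.

\subsubsection{Separation of two paths}

\begin{proof}[Proof of Theorem~\ref{thm:Lr}]
We apply Lemma~\ref{lem:lift} to the direct sum of the triples $(H,N,F)$ that correspond to the two grids. Only~\eqref{eq:separate} remains to be checked. Objects associated with $\tg$ carry a tilde.

Let $t_0\ge0$ be the last time until which the distinct paths $\gamma,\tg$ agree. We may assume that $t>t_0$. Choose a grid that contains an interval $J\supseteq[t_0,t]$ with $|J|\le6(t-t_0)$. Let $\rho$ be any number larger than the distance between the two triples for this grid at time $t$. It suffices to show that $\|G(t)-\widetilde G(t)\|_r\lesssim\rho$.

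\medskip\noindent\emph{Long intervals.} For $I\supsetneq J$ we have $a_I\le t_0$, so $\gamma|_{a_I}$, $\omega_I$, $\kappa_I$ and $v_{I-2|I|}$ are the same for the two paths. On $J$ we have $c_I=\kappa_Ic_J$. Put $\vartheta=\int_{t_0}^t(c_J-\widetilde c_J)$ and $\kappa_\infty=\inf_{I\supsetneq J}\kappa_I$. Looking at $N$ and at the coordinates of $H$ that correspond to these intervals gives
\[
\rho^2\ge\vartheta^2\Big(\kappa_\infty^2+\sum_{I\supsetneq J}\omega_I\kappa_I^2\Big)\ge e^{-2}\vartheta^2.
\]
The last step uses the telescoping identity $1-\kappa_\infty^2=\sum_{I\supsetneq J}(e^{2\omega_I}-1)\kappa_I^2$.

Consider a term $\sigma_I(t)|I|v_I$ of $F(t)$ with $|I|>|J|$. By~\eqref{eq:schedule}, it is the same for both paths unless $I+2|I|\supsetneq J$. In that case $v_I=\widetilde v_I$ and $|I|\,|\sigma_I(t)-\widetilde\sigma_I(t)|\le e^K\kappa_{I+2|I|}|\vartheta|$. By the second bound in~\eqref{eq:damped}, the total contribution of these terms to $F(t)-\widetilde F(t)$ has norm $\lesssim\rho$. Therefore
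\begin{equation}\label{eq:FJ}
\|F_J-\widetilde F_J\|_{\mathcal H}\lesssim\rho,\qquad\text{where }F_J=\int_0^t\Psi(g)+\sum_{|I|\le|J|}\sigma_I(t)|I|v_I.
\end{equation}

\medskip\noindent\emph{Short intervals.} Let $\lambda_I=\sigma_I(t)-\sigma_{\widehat I}(t)$ if $|I|<|J|$, and $\lambda_I=\sigma_I(t)$ if $|I|=|J|$. Summation by parts gives
\begin{equation}\label{eq:parts}
F_J=\sum_{|I|\le|J|}\lambda_I|I|\Psi(g_I),\qquad G(t)=\sum_{|I|\le|J|}\lambda_I|I|g_I.
\end{equation}
Indeed, if the sum in~\eqref{eq:FJ} is restricted to $|I|>2^{-n}$, the boundary term is $-\sum_{|I|=2^{-n}}\sigma_{\widehat I}(t)|I|\Psi(g_I)$. This tends to $-\int_0^t\Psi(g)$, by~\eqref{eq:schedule} and because $g$ is a step function. The second identity is the same computation with $\Psi$ replaced by the identity mapping.

The family $\{I:\ |I|<t-b_I\le5|I|\}$ has four intervals of each length. By~\eqref{eq:schedule}, outside this family $\lambda_I=0$, except when $|I|=|J|$ and $t-b_I>5|I|$. The latter terms are the same for both paths. Let $\W$ consist of the members of the family with $\rho<|I|\le|J|$, and put
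\[
h=\sum_{I\in\W}|I|\big(\lambda_I\Psi(g_I)-\widetilde\lambda_I\Psi(\widetilde g_I)\big).
\]
In both sums in~\eqref{eq:parts}, the members with $|I|\le\rho$ contribute $\lesssim\rho$ in norm. Hence
\begin{equation}\label{eq:h}
\|h\|_{\mathcal H}\lesssim\rho,\qquad\|G(t)-\widetilde G(t)-Lh\|_r\lesssim\rho.
\end{equation}

\medskip\noindent\emph{Intermediate intervals.} Let $I\in\W$ have length less than $|J|/30$. Then $t_0<b_I$ and $b_I+|I|<t$. Applying~\eqref{eq:paid} to $I^+$, we get
\[
\beta\big(G,[b_I-12|I|,b_I]\big)\lesssim\rho/|I|.
\]
Let $I^\circ$ be the leftmost member of $\W$ of length $2|I|$. Then $8|I|<t-b_{I^\circ}\le10|I|$, so both $I$ and $I^\circ$ lie in $[b_I-12|I|,b_I]$. It follows that $\|g_I-g_{I^\circ}\|_r\lesssim\rho/|I|$. Iterating the passage from $I$ to $I^\circ$, we obtain
\[
\Big\|\max_{I\in\W}g_I\Big\|_r\le\sum_{I\in\W,\ |I|\ge|J|/30}\|g_I\|_r+\sum_{I\in\W,\ |I|<|J|/30}\|g_I-g_{I^\circ}\|_r\lesssim1+\sum_{k:\ 2^k>\rho}\frac\rho{2^k}\lesssim1.
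\]
The same bound holds for $\widetilde g$. So~\eqref{eq:decode}, with $\phi=\max_{I\in\W}\max\{g_I,\widetilde g_I\}$, gives $\|Lh\|_r\lesssim\|h\|_{\mathcal H}$. Together with~\eqref{eq:h}, this completes the proof.
\end{proof}

\section{The exponent $p+1$ is sharp}

Fix $p\ge2$ and $q\in[2,p+1)$, and choose $\theta\in(0,1)$ with $q<p+\theta$. For $n\in\N$ put $\delta=n^{-1/(p+\theta)}$ and
\[
w_i(\tau)=\max\Big\{\delta,\ \dist\big(4^{-i}\tau,\Z+\tfrac12\big)\Big\}^{-\theta},\qquad i\in\{1,\dots,n\}.
\]
Let $X_n$ be $\R\times\R^n$, with the geodesic metric induced by the length element
\[
\Big(|d\tau|^p+\sum_{i=1}^nw_i(\tau)|dy_i|^p\Big)^{1/p}.
\]
The weights have tall spikes, which a forecast in the supremum norm must take into account. Inequality~\eqref{eq:MC} averages over time, and it is not affected by them. The reason is that, since $\theta<1$, integration of $|\tau|^{-\theta}$ gives Muckenhoupt's $A_1$ condition
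\begin{equation}\label{eq:A1}
\frac1{|T|}\int_Tw_i\lesssim\min_Tw_i\qquad\text{for all compact intervals }T.
\end{equation}
Here and below, the implied constants do not depend on $n$ or $i$.

\begin{proposition}\label{prop:upper}
The spaces $X_n$ are Markov $p$-convex with a constant that is independent of $n$.
\end{proposition}

\begin{proof}
We shall show that every sequence $\{x_t\}_{t\in\Z}\subseteq X_n$ satisfies
\begin{equation}\label{eq:pathwise}
\sum_{k=0}^\infty\sum_{t\in\Z}2^{-kp}d\big(x_t,\ 2x_{t-2^k}-x_{t-2^{k+1}}\big)^p\lesssim\sum_{t\in\Z}d(x_t,x_{t-1})^p.
\end{equation}
This implies~\eqref{eq:MC} by the triangle inequality, since the point $2x_{t-2^k}-x_{t-2^{k+1}}$ is the same for the two copies of the chain.

Interpolate the sequence by a locally Lipschitz curve $(\tau(t),y(t))$, running at constant speed along an almost shortest curve between consecutive integer times. Its energy
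\[
\mathcal E=\int_\R\Big(|\dot\tau|^p+\sum_iw_i(\tau)|\dot y_i|^p\Big)
\]
is at most a constant multiple of the right hand side of~\eqref{eq:pathwise}.

Fix $I\in\D_0$ with $|I|=2^k\ge1$. Let $A$ be a best uniform affine approximation of $\tau$ on $I^*$, let $v$ be its slope, and put $R=|v|+\sup_{I^*}|\tau-A|$. Take $t\in I\cap\Z$ and $u\in[A(t)-R,A(t)+R]$. We can join the two points on the left of~\eqref{eq:pathwise} by moving the first coordinate to $u$, then changing $y$, and then moving the first coordinate again. Hence
\begin{equation}\label{eq:detour}
d\big(x_t,\ 2x_{t-2^k}-x_{t-2^{k+1}}\big)^p\lesssim R^p+|I|^p\sum_iw_i(u)\beta(y_i,I^*)^p.
\end{equation}

Suppose that $R>0$, and let $T$ be the closed $R$-neighborhood of $A(I^*)$. It contains $\tau(I^*)$ and has length $25|I||v|+2R$. A given $u$ lies in $[A(t)-R,A(t)+R]$ for at most $\min\{|I|,3R/|v|\}\lesssim R|I|/|T|$ integers $t\in I$. By~\eqref{eq:A1},
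\[
\sum_{t\in I\cap\Z}\frac1{2R}\int_{A(t)-R}^{A(t)+R}w_i\lesssim\frac{|I|}{|T|}\int_Tw_i\lesssim|I|\min_{I^*}(w_i\circ\tau).
\]
Average~\eqref{eq:detour} over $u$ and sum over $t\in I\cap\Z$. The part of the left hand side of~\eqref{eq:pathwise} that corresponds to $I$ is thus at most a constant multiple of
\begin{equation}\label{eq:three}
|I|^{1-p}|v|^p+|I|\beta(\tau,I^*)^p+\sum_i|I|\beta(y_i,I^*)^p\min_{I^*}(w_i\circ\tau).
\end{equation}
If $R=0$ then $\tau$ is constant on $I^*$, and this bound follows directly from~\eqref{eq:detour}.

We now sum~\eqref{eq:three} over all $I$ with $|I|\ge1$. Since $|I||v|^p\lesssim\int_{I^*}|\dot\tau|^p$, the first terms add up to $\lesssim\sum_{k\ge0}2^{-kp}\mathcal E$. The second terms add up to $\lesssim\mathcal E$ by Lemma~\ref{lem:beta}. For the third terms, we apply Lemma~\ref{lem:beta} to the sets $\{w_i\circ\tau>\lambda\}$ and integrate over $\lambda$:
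\[
\sum_I|I|\beta(y_i,I^*)^p\min_{I^*}(w_i\circ\tau)\lesssim\int_0^\infty\int_{\{w_i\circ\tau>\lambda\}}|\dot y_i|^p\,dt\,d\lambda=\int_\R w_i(\tau)|\dot y_i|^p.
\]
Summing over $i$ gives~\eqref{eq:pathwise}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $X$ be the $\ell_p$ sum of the pointed spaces $(X_n,0)$. It is separable and geodesic, and it is Markov $p$-convex by Proposition~\ref{prop:upper}. Suppose that $S$ is a subset of a $q$-convex Banach space, and that $f:S\to X$ is $1$-Lipschitz and satisfies~\eqref{eq:LQ}.

Assign independent uniform signs $\xi_I$ to the intervals $I\in\D_0$ which lie in $[0,4^n)$ and have length $4^i$ for some $i\in\{1,\dots,n\}$. Define a random curve $[0,4^n]\to X_n\subseteq X$ by $\tau(t)=t$ and
\[
y_i(t)=n^{-1/p}\,\xi_I\min\{t-a_I,\ b_I-t,\ |I|/4\}\qquad\text{for }t\in\overline I,\ |I|=4^i.
\]
We have $w_i\le4$ wherever $\dot y_i\ne0$, so the speed of this curve is at most $3$. Lift its values at integer times successively by~\eqref{eq:LQ}, making each choice according to a fixed rule that depends only on the past. Interpolate affinely, and extend by constants outside $[0,4^n]$. We obtain a random $3c$-Lipschitz curve $z$.

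Let $|I|=4^i$, and consider the effect of flipping $\xi_I$. At the midpoint of $I$, which is an integer, $y_i$ changes by $n^{-1/p}|I|/2$. A curve of length at most $\delta|I|$ between the two resulting points stays in the region where $w_i=\delta^{-\theta}$. Its length is therefore at least $\delta^{-\theta/p}n^{-1/p}|I|/2=\delta|I|/2$. So the two points are at distance at least $\delta|I|/2$, and so are their lifts.

On the other hand, the flip does not change $z$ before time $a_I$. It follows that $\beta(z,I^*)\gtrsim\delta$ for at least one of the two values of $\xi_I$. By Lemma~\ref{lem:beta},
\[
n\delta^q4^n\lesssim\E\sum_I\beta(z,I^*)^q|I|\lesssim c^q4^n.
\]
Thus $c^q\gtrsim n^{1-q/(p+\theta)}$ for all $n$, which is impossible.
\end{proof}

\section{Markov $p$-convexity implies Markov $q$-convexity}

The following argument is a Calder\'on--Zygmund decomposition that respects the direction of time, in the manner of F.~Riesz's rising sun lemma. It does not need any curves in $X$.

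\begin{proof}[Proof of Theorem~\ref{thm:monotone}]
Fix a Markov chain and a function $f$, and write
\[
d_t=d\big(f(M_t),f(M_{t-1})\big),\qquad D_{k,t}=d\big(f(M_t),f(\widetilde M_t(t-2^k))\big).
\]
We may assume that $\sum_t\E\,d_t^q<\infty$. Fix $m\in\Z$. We shall prove that for all $\lambda>0$,
\begin{equation}\label{eq:weak}
\sum_{k=0}^\infty\ \sum_{t\ge m+2^k}\Pr\big[D_{k,t}>5\lambda2^k\big]\lesssim\E\sum_t(d_t/\lambda)^p\one_{\{d_t>\lambda/2\}}.
\end{equation}
The theorem follows by multiplying by $\lambda^{q-1}$, integrating over $\lambda$, and letting $m\to-\infty$.

Define $Q_m=0$ and $Q_t=\max\{0,Q_{t-1}+d_t-\lambda\}$ for $t>m$. Let $a(t)$ be the last time $a\le t$ with $Q_a=0$. A \emph{busy period} is a maximal run of consecutive times at which $Q_t>0$. Busy periods are almost surely finite, since $d_t\to0$. The average of $d_t$ over a busy period exceeds $\lambda$, so the steps with $d_t>\lambda/2$ account for at least half of the distance traveled during it. Consequently,
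\begin{equation}\label{eq:busy}
\sum_{t:\ Q_t>0}\Big(\frac{d_t}\lambda+\frac{d_t^p}{\lambda^p}\Big)\lesssim\sum_t(d_t/\lambda)^p\one_{\{d_t>\lambda/2\}}.
\end{equation}

For $a\ge m$ define a process $Y^a$ as follows. It equals $f(M_a)$ at all times $t\le a$. If a busy period begins at time $a+1$, then $Y^a_t=f(M_t)$ during that period. At all other times $Y^a$ does not move. Then $Y^a_t$ is a function of the Markov chain $(t,M_m,\dots,M_{\max\{t,a\}})$.

For $t-2^k\ge a$, letting this chain evolve independently after time $t-2^k$ amounts to computing $Y^a_t$ from $\widetilde M(t-2^k)$ instead of $M$. Denote the result by $\widetilde Y^a_{k,t}$. Applying~\eqref{eq:MC} for each $a$, and summing over $a$, gives
\begin{equation}\label{eq:pieces}
\sum_{a\ge m}\ \sum_{k=0}^\infty\ \sum_{t\ge a+2^k}\Pr\big[d(Y^a_t,\widetilde Y^a_{k,t})>\lambda2^k\big]\le\Pi^p\,\E\sum_{t:\ Q_t>0}(d_t/\lambda)^p.
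\end{equation}

Now fix $k$ and $t\ge m+2^k$. Let $a=a(t-2^k)$, which is the same for both copies of the chain. If $a(t)=a$ then $Y_t^a=f(M_t)$. Otherwise $a(t)>t-2^k$, and $Y^a_t=f(M_u)$ for some $u\in[t-2^k,t]$. In this case the recursion for $Q$ gives
\[
d\big(Y^a_t,f(M_t)\big)\le\sum_{j=u+1}^td_j\le\lambda2^k+Q_t.
\]
The same holds for the second copy. Therefore, if $D_{k,t}>5\lambda2^k$, then either $d(Y^a_t,\widetilde Y^a_{k,t})>\lambda2^k$, or one of the two copies satisfies
\begin{equation}\label{eq:fresh}
t-a(t)<2^k<Q_t/\lambda.
\end{equation}

The first possibility is controlled by~\eqref{eq:pieces} and~\eqref{eq:busy}. For the second, consider a busy period in which the total distance traveled is $\ell$. During this period $Q_t\le\ell$, so it contributes at most $\sum_{k\ge0:\,2^k<\ell/\lambda}2^k\le2\ell/\lambda$ pairs $(k,t)$ that satisfy~\eqref{eq:fresh}. The two copies have the same law, so another application of~\eqref{eq:busy} gives~\eqref{eq:weak}.
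\end{proof}

\section{Discussion and open problems}

The endpoints $q=p+1$ in Theorem~\ref{thm:main} and $q=p$ in Theorem~\ref{thm:banach} are not settled here. The most interesting case is whether every $2$-convex Banach space is a subquotient of Hilbert space. The assumption $q>s$ in Proposition~\ref{prop:forecast} is used only to add up the revisions that are made at different scales. The proof of Theorem~\ref{thm:Lr} avoids it by using the lattice structure of $L_r$. A negative answer would single out a new class of Banach spaces, defined in metric terms, which contains $L_r$ for $r\in(1,2]$ and is strictly smaller than the class of $2$-convex spaces. The Schatten classes are a natural test case.

It would also be interesting to have a finite dimensional counterpart of Corollary~\ref{cor:char}. A subquotient of $\R^n$ is doubling and Markov $2$-convex. Is every doubling subquotient of Hilbert space a subquotient of some $\R^n$?

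\end{document}
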